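# A measurable Riemann mapping theorem for CR structures of small dilatation on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the tangential Beltrami system $\bar\partial_bF=\mu\,\partial_bF$ on the unit sphere of $\mathbb C^{n+1}$, $n\ge1$, for bounded measurable coefficients of small norm subject to an integrability condition. The solution is a homeomorphism onto a hypersurface of $\mathbb C^{n+1}$, with two-sided Hölder bounds that involve no derivative of $\mu$. As a consequence, every smooth embeddable CR structure of small dilatation is the boundary of a strictly pseudoconvex domain in $\mathbb C^{n+1}$. The main difficulty is injectivity. We obtain it by multiplying a solution given by a Neumann series by a scalar solution, which is constructed one scale at a time.

## 1. Introduction

The measurable Riemann mapping theorem (see [Bo], [AB]) provides a homeomorphic solution of the plane Beltrami equation, with Hölder bounds depending only on the sup norm of the coefficient. Korányi and Reimann [KR1], [KR2] showed that quasiconformal maps of the Heisenberg group, or equivalently of the CR sphere, satisfy a tangential Beltrami system. They proved an infinitesimal existence theorem by means of flows. Existence for a prescribed measurable coefficient has remained open; see the survey [Pl].

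Two classical facts dictate the form of an answer. The image cannot be required to be the sphere, because of the Cartan–Chern–Moser curvature. And some integrability condition is needed, since Rossi's structures on $S^3$ have arbitrarily small coefficient and only even CR functions ([Ro], [BE]). The problem is therefore to find, for an integrable $\mu$, an injective solution with values in $\mathbb C^{n+1}$, controlled by $\|\mu\|_\infty$ alone. We solve it in every dimension when $\|\mu\|_\infty$ is small. We do not treat large norms or coefficients given only locally, and we do not claim that our conditions on a measurable coefficient are necessary.

The closest earlier results require derivatives of $\mu$. Smooth integrable structures on the sphere embed in some $\mathbb C^m$ when $n\ge2$ [BM]. Embeddings in $\mathbb C^{n+1}$ of deformations that are small in a differentiable topology are due to Tanaka [Ta] for $n\geq 2$, and to Burns–Epstein [BE], Lempert [Le] and Bland [Bl] for $n=1$. The local embedding theorem of Gong and Webster [GW] assumes more than three derivatives. Sobolev solutions of Beltrami equations on Rossi spheres are constructed in [BDE].

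As in the plane, a Neumann series gives a solution $f$ close to the identity. This does not yield injectivity: even for $\mu=0$, a solution close to the identity in a Hölder norm can identify boundary points. We show, however, that the projectivization of $f$ supplies $n$ good coordinates at every scale. We then seek $F=e^vf$ and build the scalar solution $v$ so that it supplies the last coordinate, modulo quadratic polynomials in the first $n$. Subsection 3.4, which contains this construction, is the core of the paper. The comparison with polynomials on shrinking balls is Campanato's method, and the removal of errors by local pieces with improved decay is in the spirit of Vitushkin's localization scheme. In the last section we study the domain bounded by the image.

## 2. Measurable CR structures on the sphere

Let $\mathbb S$ be the unit sphere of $\mathbb C^N$, where $N=n+1\ge2$, and put $Q=2N$. We use the metric
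$$d(\zeta,\xi)=|1-\langle\zeta,\xi\rangle|^{1/2}.$$
Its closed balls $B(x,r)$, $r\le2$, have measure comparable to $r^Q$ [Ru, Ch. 5]. We write $\nabla u=\partial_bu+\bar\partial_bu$ for the horizontal differential. The symbol $\nabla^j$ stands for all products of $j$ vector fields taken among the $\bar\zeta_k\partial_l-\bar\zeta_l\partial_k$ and their conjugates. The corresponding Folland–Stein spaces are denoted by $W^{j,q}$. For $p>Q$ we have Morrey's inequality
$$|u(\zeta)-u(\xi)|\le C\,d(\zeta,\xi)^{1-Q/p}\|\nabla u\|_p. \tag{1}$$

A *Beltrami coefficient* is a measurable field of linear maps $\mu:T^{0,1}\mathbb S\to T^{1,0}\mathbb S$ with $\|\mu\|_\infty<1$. It defines the subbundle $T_\mu=\{\bar L-\mu\bar L\}$. A *solution* is a function $u\in W^{1,2}$ annihilated by $T_\mu$, which we write as
$$\bar\partial_bu=\mu\,\partial_bu. \tag{2}$$
The Cayley transform carries (2) to the system of Korányi and Reimann and preserves $\|\mu\|_\infty$. Holomorphic functions of continuous solutions are again solutions.

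A smooth coefficient is *embeddable* if $T_\mu$ is involutive and finitely many smooth solutions embed $\mathbb S$ in some $\mathbb C^m$. For $n\ge2$, involutivity is enough [BM].

For $n=1$, put $L=\bar\zeta_2\partial_1-\bar\zeta_1\partial_2$. Then (2) reads $\bar Lu=\mu Lu$ with a scalar $\mu$. A function has *weight* $k$ if $u(e^{it}\zeta)=e^{ikt}u(\zeta)$.

**Theorem 1.** *Let $n\ge1$, $p\ge2Q$ and $0<\gamma<1$. There are $\varepsilon,c>0$, depending only on $n,p,\gamma$, with the following property. Let $\|\mu\|_\infty\le\varepsilon$, and assume one of the following conditions.*

*(a) $\mu$ is an almost everywhere limit of smooth embeddable coefficients of norm at most $\varepsilon$.*

*(b) $n\ge2$, the ordinary first derivatives of $\mu$ belong to $L^3$, and $T_\mu$ is involutive almost everywhere.*

*(c) $n=1$, and the Fourier series of $\mu$ contains only weights $\ge4$.*

*Then there is a map $F\in W^{1,p}(\mathbb S,\mathbb C^{n+1})$ whose components solve (2), such that $\|F-\mathrm{id}\|_{W^{1,p}}\le\gamma$ and*
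$$c\,d(x,\zeta)^{2+\gamma}\le|F(x)-F(\zeta)|\le c^{-1}d(x,\zeta)^{1-Q/p}\qquad(x,\zeta\in\mathbb S). \tag{3}$$

The identity satisfies $d^2\le|x-\zeta|\le\sqrt2\,d$, and both orders are attained. The exponents in (3) can thus be taken arbitrarily close to those of the standard embedding.

In the plane, the analogue of (a) holds for every coefficient. In (b), the size of the derivatives plays no role and $\mu$ need not be continuous. Condition (c) is that of Burns and Epstein [BE], here with no regularity assumption.

## 3. Proof of Theorem 1

### 3.1. First step: a linear form of the integrability condition.

Let $\Pi$ be the Szegő projection. Its kernel is $(1-\langle\zeta,\xi\rangle)^{-N}$ for the normalized measure. Let $K=G\bar\partial_b^*$, where $G$ is the partial inverse of $\bar\partial_b^*\bar\partial_b$ on functions. We use the following standard facts ([FS], [BG, §25]).

* $K\bar\partial_b=I-\Pi$ and $\Pi K=0$. The operator $\bar\partial_bK$ is the orthogonal projection onto the range of $\bar\partial_b$, which is closed.
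* $K$ is bounded from $W^{j,q}$ to $W^{j+1,q}$ for $j\ge0$ and $1<q<\infty$.
* Off the diagonal, its kernel satisfies $|\nabla^j_\zeta K(\zeta,\xi)|\le C_j\,d(\zeta,\xi)^{1-Q-j}$.

For small $\varepsilon$, the series
$$R=\sum_{j\ge0}(K\mu\partial_b)^j$$
converges on $W^{1,q}$ for $q=2,Q,p$, and
$$\|Rh-h\|_{W^{1,q}}\le C\varepsilon\|\nabla h\|_q. \tag{4}$$
Every solution $u$ satisfies $u=\Pi u+K\mu\partial_bu$, that is, $u=R\Pi u$.

In this section a *CR function* means one for the standard structure. We call $\mu$ *admissible* if every holomorphic polynomial is the Szegő projection of a solution. By density, $Rh$ is then a solution for every CR function $h\in W^{1,2}$. This is the only property of $\mu$, besides its smallness, that the later steps use.

**Lemma 3.1.** *For small $\varepsilon$, each of (a), (b), (c) implies that $\mu$ is admissible. If $\mu$ is admissible, so is its pullback by any automorphism $\varphi$ of the ball.*

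*Proof. Case (b).* Extend a $(0,1)$-form $\beta$ by zero on $T^{1,0}\mathbb S$ and on the Reeb field. Define
$$\mathcal D\beta(\bar L_1,\bar L_2)=d\beta(\bar L_1-\mu\bar L_1,\ \bar L_2-\mu\bar L_2).$$
This operator has coefficients quadratic in $\mu$, and
$$|\mathcal D\beta-\bar\partial_b\beta|\le C\varepsilon(|\beta|+|\nabla\beta|).$$
Since $n\ge2$, smooth $(0,1)$-forms satisfy $\|\beta\|_{W^{1,2}}\le C(\|\bar\partial_b\beta\|_2+\|\bar\partial_b^*\beta\|_2)$ ([Fo], [FS]). Absorbing the error gives
$$\|\beta\|_{W^{1,2}}\le C(\|\mathcal D\beta\|_2+\|\bar\partial_b^*\beta\|_2). \tag{5}$$

For smooth $u$, the form $\beta=\bar\partial_bu-\mu\partial_bu$ agrees with $du$ on $T_\mu$. Involutivity and Cartan's formula give $\mathcal D\beta=0$. By density this holds in the sense of distributions for all $u\in W^{1,p}$.

Take $u=Rh$ with $h$ a holomorphic polynomial. Then $\beta=(\bar\partial_bK-I)\mu\partial_bu$, so $\bar\partial_b^*\beta=0$ as well. Mollify $\beta$ in charts, using a partition of unity. The commutator of a mollifier with a first order operator whose coefficients have derivatives in $L^3$, applied to a function in $L^6$, tends to zero in $L^2$ [DL, Lemma II.1]. Since $p\ge6$, we obtain smooth forms $\beta_j\to\beta$ with $\mathcal D\beta_j\to0$ and $\bar\partial_b^*\beta_j\to0$ in $L^2$. By (5), $\beta=0$.

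*Case (a).* Suppose first that $\mu$ itself is smooth and embeddable. For $n\ge2$, case (b) applies.

For $n=1$, the map $\Pi$ from the $L^2$ kernel of $\bar L-\mu L$ to the Hardy space is Fredholm [E1]. By [E2], its index is, up to sign, the difference of the values of
$$\dim H^{0,1}+\tfrac14(\text{signature}+\text{Euler characteristic})$$
on complex surfaces filling the two structures. A minimal holomorphic filling of the standard contact $S^3$ is diffeomorphic to the ball ([El], [BO]). It contains no exceptional curve and is therefore Stein. Hence the index is zero.

Let $u$ lie in this $L^2$ kernel, with $\Pi u=h$ a polynomial. Regularize by convolution over $SU(2)$, which commutes with $\Pi$. By Friedrichs' lemma, the regularizations satisfy $(\bar L-\mu L)u_j\to0$ in $L^2$. Hence $(I-K\mu\partial_b)u_j\to h$ in $W^{1,2}$, and $u=Rh\in W^{1,2}$. Taking $h=0$ shows that the Fredholm map is injective. It is therefore surjective, and $\mu$ is admissible.

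Now let $\mu_j\to\mu$ as in (a). The solutions $R_{\mu_j}h$ are bounded in $W^{1,2}$. A weak limit has Szegő projection $h$. It solves (2) because $\mu_j\to\mu$ boundedly almost everywhere.

*Case (c).* Both $L$ and $K$ lower weights by $2$. If $h$ is a polynomial without constant term, every term of $Rh$ has weights $\ge1$, and $\mu LRh$ has weights $\ge3$. The orthogonal complement of the range of $\bar L$ is $\ker L$, which has weights $\le0$. Thus $\bar LK(\mu LRh)=\mu LRh$, and $Rh$ is a solution.

*Invariance.* Pullback by $\varphi$ preserves $\|\mu\|_\infty$ and $\|\nabla u\|_Q$. For a CR function $h\in W^{1,Q}$, the function $u=(R(h\circ\varphi^{-1}))\circ\varphi$ is a solution for $\varphi^*\mu$. By (4),
$$\|\nabla(\Pi u-h)\|_Q\le C\varepsilon\|\nabla h\|_Q.$$
So $h\mapsto\Pi u$ is onto modulo constants, and constants are solutions. $\square$

### Parameters and local norms.

Put $\theta=\gamma/4$. We use four positive parameters
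$$t_0,\quad\delta,\quad\rho,\quad r_0,$$
chosen in this order, each sufficiently small in terms of $n,p,\gamma$ and the preceding ones. We then set
$$\eta=r_0^{1/2},\qquad\varepsilon=r_0^4.$$
The constants $C$ below depend only on $n,p,\gamma$, and the $C_j$ also on $j$. In particular they are independent of the four parameters. From now on $\mu$ is admissible and solutions are taken in $W^{1,p}$.

Define
$$\|u\|_{x,r}=\sup_{B(x,r)}|u|+r^{1-Q/p}\|\nabla u\|_{L^p(B(x,r))}.$$
This norm is submultiplicative and increases with the ball. On a ball of radius comparable to $r$, we use two notations:

* $u=O(A)$ means that this norm is at most $CA$;
* $u=\mathrm{Reg}(A)$ means that $u$ is smooth and $r^j|\nabla^ju|\le C_jA$ for all $j\ge0$.

We put $D=D(x,y)=1+d(x,y)/r$. If one of the two points runs over an $r$-separated set, then $\sum D^{-Q-1}\le C$.

The model coordinates at $x$ and scale $r$ are the CR functions
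$$z=z_{x,r}=\frac{\zeta-\langle\zeta,x\rangle x}{r}\in x^\perp,\qquad w=w_{x,r}=\frac{1-\langle\zeta,x\rangle}{r^2}.$$
In them the sphere is $2\operatorname{Re}w=|z|^2+r^2|w|^2$, and $B(x,tr)=\{|w|\le t^2\}$. These hypersurfaces converge smoothly to the Heisenberg quadric as $r\to0$.

For small $r$, the functions $(z,\operatorname{Im}w)$ are coordinates in which $B(x,r)$ is star-shaped. The coordinate derivatives are combinations of $r\nabla$ and $r^2\nabla^2$ with uniformly smooth coefficients. Consequently a function that is $\mathrm{Reg}(1)$ has bounded coordinate derivatives of each order, and
$$\operatorname{osc}_{B(x,r)}h\le C\sup_{B(x,r)}\big(r|\nabla h|+r^2|\nabla^2h|\big). \tag{6}$$

**Lemma 3.2.** *Let $\alpha$ be a $(0,1)$-form supported in $B(x,6r)$, and put $A=r^{1-Q/p}\|\alpha\|_p$.*

*(i) $K\alpha=O(A)$ on every ball of radius $r$.*

*(ii) If $\alpha=0$ on $B(x,2r)$, then $K\alpha=\mathrm{Reg}(A)$ on $B(x,r)$.*

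*(iii) If $r\alpha=\mathrm{Reg}(1)$, then $K\alpha=\mathrm{Reg}(1)$.*

*In particular, if $g\in W^{1,p}$ is supported in $B(x,6r)$ and is $O(1)$, respectively $\mathrm{Reg}(1)$, then so is $\Pi g$ on every ball of radius $r$.*

*Proof.* Since $p>Q$, the kernel bounds and Hölder's inequality give $\sup|K\alpha|\le CA$ and (ii). The gradient bound in (i) is the $L^p$ boundedness of $\nabla K$. In (iii) we have $\|\nabla^jK\alpha\|_p\le C_jr^{Q/p-j}$ for $j\ge1$. We conclude by the inequality $\sup|u|\le Cr^{-Q/p}(\|u\|_p+r\|\nabla u\|_p)$, which follows from (1). Finally, $\Pi g=g-K\bar\partial_bg$. $\square$

### 3.2. Second step: solutions concentrated near a point.

In this step we fix $y\in\mathbb S$ and $r\le r_0$.

**Lemma 3.3.** *Let $h$ be a CR function with $\|h\|_{x,r}\le D(x,y)^{-2}$ for all $x$. There is a solution $\tilde h$ with*
$$\|\tilde h-h\|_{x,r}\le C\varepsilon D(x,y)^{-1/2}\qquad\text{for all }x.$$

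*Proof.* Let $\varphi$ be the involution of the ball exchanging $0$ and $a=(1-r^2)y$. By [Ru, Theorem 2.2.2],
$$d(\varphi\zeta,\varphi\xi)^2=\kappa(\zeta)\kappa(\xi)\,d(\zeta,\xi)^2,\qquad\kappa(\zeta)=\frac{(1-|a|^2)^{1/2}}{|1-\langle\zeta,a\rangle|}.$$
The horizontal differential of $\varphi$ is conformal with factor $\kappa$, and its Jacobian is $\kappa^Q$. On $B(x,r)$ we have $\kappa\asymp r^{-1}D^{-2}$. Therefore
$$\|\nabla(u\circ\varphi)\|_p^p=\int|\nabla u|^p\kappa^{Q-p}\asymp\sum_xD^{2(p-Q)}\big(r^{1-Q/p}\|\nabla u\|_{L^p(B(x,r))}\big)^p, \tag{7}$$
where $x$ runs over any maximal $r$-separated set. For $u=h$, the sum is at most $\sum D^{-2Q}\le C$.

By Lemma 3.1, we may apply the operator $R$ of $\varphi^*\mu$ to $h\circ\varphi$ and compose with $\varphi$. After adding a constant, we get a solution $\tilde h=h+E$ with
$$\|\nabla(E\circ\varphi)\|_p\le C\varepsilon,\qquad E(-y)=0.$$
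By (7), the gradient part of $\|E\|_{x,r}$ is at most $C\varepsilon D^{-2(1-Q/p)}$. Since $\kappa(-y)\asymp r$, we have $d(\varphi\zeta,\varphi(-y))\le C/D$ on $B(x,r)$. So (1) gives $|E|\le C\varepsilon D^{-(1-Q/p)}$ there. Both bounds suffice, since $p\ge2Q$. $\square$

**Lemma 3.4.** *Put $m=Q+2$. Let $g\in W^{1,p}$ be supported in $B(y,2r)$, with $\|g\|_{y,2r}\le A$. There is a solution $V$ such that, on $B(x,r)$,*
$$V=\begin{cases}\Pi g+\mathrm{Reg}(A)+O(\varepsilon A)&\text{if }d(x,y)\le4r,\\[2pt] \mathrm{Reg}(AD^{-m})+O(\varepsilon AD^{-m})&\text{if }d(x,y)>4r.\end{cases}$$

*Proof.* We may take $A=1$. Put $M=2m$, extend $\Pi g$ holomorphically to the ball, and set
$$V^0(\zeta)=\sum_{j=0}^M(-1)^j\binom Mj(\Pi g)\big((1-jr^2)\zeta\big).$$
For $0\le s\le1/2$ we have
$$|1-(1-s)\langle\zeta,\xi\rangle|\asymp s+d(\zeta,\xi)^2,\qquad|\nabla_\zeta\langle\zeta,\xi\rangle|\le Cd(\zeta,\xi).$$
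Hence
$$\big|\nabla_\zeta^i\partial_s^l(1-(1-s)\langle\zeta,\xi\rangle)^{-N}\big|\le C_{i,l}\,(s+d(\zeta,\xi)^2)^{-N-l-i/2}.$$
With $l=0$, this shows that the terms $j\ge1$ are $\mathrm{Reg}(1)$. With $l=M$, it shows that the finite difference $V^0$ is $\mathrm{Reg}(D^{-Q-2M})$ on $B(x,r)$ when $d(x,y)>4r$.

Let $\psi=r^2/(1-(1-r^2)\langle\zeta,y\rangle)$. On $B(x,r)$ we have $\psi=O(D^{-2})$ and $\psi^{-1}=O(D^2)$. Together with Lemma 3.2, this shows that the CR function $h=\psi^{-M}V^0$ is $O(D^{-Q})$.

Apply Lemma 3.3 to $\psi$ and to $h$, and put $V=\tilde\psi^M\tilde h$. This is a solution. Each of its $M+1$ factors is $O(D^{-1/2})$ and differs from its model by $O(\varepsilon D^{-1/2})$. Thus $V-V^0=O(\varepsilon D^{-m})$. $\square$

### 3.3. Third step: the tangential coordinates.

Let $f=R(\mathrm{id})$, so that $\|f-\mathrm{id}\|_{W^{1,p}}\le C\varepsilon$. On $B(x,1/2)$ we have $|\langle f,x\rangle-1|\le1/3$. There we define the local solutions $\log\langle f,x\rangle$ and
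$$\pi_x=\frac f{\langle f,x\rangle}-\xi_x\in x^\perp,\qquad\text{where }\ \xi_x=\frac{f(x)}{\langle f(x),x\rangle}.$$

**Lemma 3.5.** *For every $x$ and every $r\le r_0$ there is $A_{x,r}\in GL(x^\perp)$ with*
$$\|A_{x,r}\|\le Cr^{-1-\theta},\qquad\|A_{x,r}\pi_x-z_{x,r}\|_{x,16r}\le C\eta.$$

*Proof.* Since $z_{x,r}=16z_{x,16r}$, it suffices to prove the estimates with the norm $\|\cdot\|_{x,r}$, for $r\le16r_0$.

Let $\ell\ne0$ be a linear form with $\ell(f(x))=0$, and put $u=\ell\circ f$. Then
$$u=\ell+K\alpha,\qquad\alpha=\mu\partial_bu.$$
Let $\Gamma(t)$ be the $L^p$ mean of $|\nabla u|$ over $B(x,t)$. We have $|\ell(x)|\le C\varepsilon|\ell|$, so (4) gives $\Gamma(t)\asymp|\ell|$ for $t\ge16r_0$. Suppose that, for a given $r\le 16r_0$,
$$\Gamma(t)\le C'(t/r)^\theta\,\Gamma(r)\qquad(t\ge r). \tag{8}$$
Here $C'$ is fixed, equal to $16$ times a bound for the ratios $\Gamma(t)/\Gamma(t')$ with $t,t'\ge16r_0$. In particular $|\ell|\le Cr^{-\theta}\Gamma(r)$.

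By Lemma 3.2, the part of $\alpha$ in $B(x,2r)$ contributes $O(\varepsilon r\Gamma(r))$ to $u$. Let $h$ be the sum of $\ell$ and the contribution of the rest of $\alpha$. On $B(x,r)$, for $j\ge2$, summation over dyadic annuli gives
$$r^j|\nabla^jh|\le C_jr^2|\ell|+C_j\varepsilon r\sum_{i\ge1}2^{i(1-j)}\Gamma(2^{i+1}r)\le C_j\eta\,r\Gamma(r).$$
By (6) applied to $\nabla h$, we get $|\nabla h(x)|\le C\Gamma(r)$. Subtract from $h$ the function $a_0+a\cdot z+b\cdot\bar z$ having the same value and horizontal differential at $x$. Two applications of (6) give
$$u=a_0+a\cdot z+b\cdot\bar z+O(\eta r\Gamma(r))\quad\text{on }B(x,r).$$
Since $u(x)=0$ and $|\bar\partial_bu|\le\varepsilon|\nabla u|$, both $a_0$ and $b$ are bounded by $C\eta r\Gamma(r)$. Hence
$$|a|\asymp r\Gamma(r),\qquad u=a\cdot z+O(\eta|a|),\qquad|\ell|\le Cr^{-1-\theta}|a|. \tag{9}$$

The length of $\nabla(a\cdot z)$ is constant on $B(x,r)$ up to a relative error $Cr$. So (9) shows that any two values of $\Gamma$ on $[r/2,r]$ have ratio at most $1+C\eta\le2^\theta$. Starting at $r=16r_0$ and halving repeatedly, we obtain (8), and hence (9), for every $r\le16r_0$.

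The coefficient $a$ depends linearly on $\ell$. By (9), the map $\ell\mapsto a$ is an isomorphism between spaces of dimension $n$. Choose $\ell_1,\dots,\ell_n$ corresponding to orthonormal coordinates $z_1,\dots,z_n$ on $x^\perp$, and put
$$A_{x,r}=\langle f(x),x\rangle\,(\ell_1,\dots,\ell_n)|_{x^\perp}.$$
This map is invertible, because the common kernel $\mathbb Cf(x)$ of the $\ell_j$ is transverse to $x^\perp$. Moreover
$$(A_{x,r}\pi_x)_j=\ell_j(f)\,\frac{\langle f(x),x\rangle}{\langle f,x\rangle}.$$
The first factor is $z_j+O(\eta)$ by (9). The second is $1+O(r^{1/2})$ by (1). $\square$

### 3.4. Fourth step: construction of the normal coordinate by iteration over the scales.

We look for $F=e^vf$. This leaves every $\pi_x$ unchanged and replaces $\log\langle f,x\rangle$ by $v+\log\langle f,x\rangle$.

We say that a solution $v$ satisfies $(H_r)$ if, for every $x$, there are a number $\lambda_x\ne0$ and a holomorphic polynomial $P_x$ of degree at most $2$ on $x^\perp$ such that
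$$e_x:=v+\log\langle f,x\rangle-P_x(\pi_x)-\lambda_xw_{x,r}\quad\text{satisfies}\quad\|e_x\|_{x,16r}\le\delta|\lambda_x|.$$
No regularity in $x$ is required, and no bound is imposed on $P_x$.

#### 3.4.1. The estimate for one change of scale.

**Lemma 3.6.** *Assume $(H_r)$ with $r\le r_0$, and let $d(x,y)\le4r$. Then $\frac12\le|\lambda_y/\lambda_x|\le2$, and*
$$e_y-e_x=\mathrm{Reg}(|\lambda_x|)+O(\eta|\lambda_x|)\quad\text{on }B(x,6r).$$

*Proof.* Write $z=z_{x,r}$, $Z=A_{x,r}\pi_x$ and $\Lambda=|\lambda_x|+|\lambda_y|$. The function
$$\Phi(\tau)=\log\langle\tau+\xi_x,y\rangle+P_x(\tau)-P_y\Big(\frac{\tau+\xi_x}{\langle\tau+\xi_x,y\rangle}-\xi_y\Big)$$
is holomorphic on $\{\tau\in x^\perp:|\tau|<1/4\}$, a set which contains $\pi_x(B(x,12r))$. With $H=\Phi\circ A_{x,r}^{-1}$, we have
$$e_y-e_x=H(Z)+\lambda_xw_{x,r}-\lambda_yw_{y,r}. \tag{10}$$
Thus $|H(Z)|\le C\Lambda$ on $B(x,12r)$.

This ball contains the points $(1-r^2|z|^2)^{1/2}x+rz$ with $|z|\le12$, and at these points $|Z-z|\le1$. By Brouwer's theorem, the values of $Z$ cover the ball of radius $11$ in $x^\perp$. So $H$ is holomorphic and bounded by $C\Lambda$ on that ball. On $B(x,6r)$ we have $|z|<9$, and Cauchy's estimates give
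$$H(Z)=H(z)+O(\eta\Lambda),\qquad H(z)=\mathrm{Reg}(\Lambda).$$

Now subtract the values of (10) at $x$ and at $e^{ir^2}x$. Since $z=0$ at both points, we obtain
$$|\lambda_x-\langle x,y\rangle\lambda_y|\le C(\delta+\eta)\Lambda.$$
This proves the first assertion. The second then follows from (10). $\square$

For a polynomial $P$, let $|P|$ denote its supremum on the unit ball of $x^\perp$.

**Proposition 3.7.** *Assume $(H_r)$ with $r\le r_0$, and assume that*
$$|\lambda_y|\le8D(x,y)|\lambda_x|\quad\text{for all }x,y. \tag{11}$$
*Then there are a solution $v'$, numbers $\lambda_x'$ and holomorphic polynomials $P'_x$ of degree at most $2$ such that*
$$\|v'-v\|_{x,r}\le C\delta|\lambda_x|,\qquad\tfrac12\le\frac{|\lambda'_x|}{\rho^2|\lambda_x|}\le2,\qquad|P'_x-P_x|\le C|\lambda_x|r^{-2-2\theta}, \tag{12}$$
*and, for $0<t\le1$,*
$$\big\|v'+\log\langle f,x\rangle-P'_x(\pi_x)-\lambda'_xw_{x,\rho r}\big\|_{x,tr}\le C(t^3+\eta)|\lambda_x|. \tag{13}$$
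*In particular, $v'$ satisfies $(H_{\rho r})$.*

*Proof.* Let $y$ run over a maximal $r$-separated set. Let $\chi_y=\mathrm{Reg}(1)$ be a partition of unity with supports in $B(y,2r)$. Let $V_y$ be the solution that Lemma 3.4 associates with $\chi_ye_y$, and put
$$v'=v-\sum_yV_y.$$
By (11) and $\sum D^{1-m}\le C$, the first inequality in (12) holds.

*Removal of the irregular part.* Fix $x$ and write $\lambda=\lambda_x$. Let $\sum'$ denote summation over the $y$ with $d(x,y)\le4r$, and put $\chi=\sum'\chi_y$. Then $\chi=1$ on $B(x,2r)$, and $\chi$ is supported in $B(x,6r)$. On $B(x,r)$, Lemma 3.4 and (11) give
$$\sum_yV_y=\Pi(\chi e_x)+{\sum}'\,\Pi\big(\chi_y(e_y-e_x)\big)+\mathrm{Reg}(|\lambda|)+O(\varepsilon|\lambda|).$$
The sum $\sum'$ has boundedly many terms. By Lemmas 3.6 and 3.2, it is $\mathrm{Reg}(|\lambda|)+O(\eta|\lambda|)$. On the same ball,
$$e_x-\Pi(\chi e_x)=K(\chi\bar\partial_be_x)+K(e_x\bar\partial_b\chi).$$
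Since $e_x+\lambda w$ is a local solution and $\bar\partial_bw=0$, we have $\bar\partial_be_x=\mu\partial_b(e_x+\lambda w)$. By Lemma 3.2, the first term on the right is $O(\varepsilon|\lambda|)$ and the second is $\mathrm{Reg}(|\lambda|)$.

Consider the local solution
$$g=\lambda^{-1}\big(v'+\log\langle f,x\rangle-P_x(\pi_x)\big)=w+\lambda^{-1}\Big(e_x-\sum_yV_y\Big).$$
We have shown that, on $B(x,r)$,
$$g=w+h+e,\qquad h=\mathrm{Reg}(1),\qquad e=O(\eta). \tag{14}$$
Also $g-w=O(\delta)$, so $\sup|h|\le C\delta$.

*Taylor expansion.* Expand $h$ at $x$ to weighted order two, giving weight $1$ to $z,\bar z$ and weight $2$ to $\operatorname{Im}w$. Substituting $i\operatorname{Im}w=w-\frac12|z|^2-\frac12r^2|w|^2$, we get
$$h=T(z)+\sigma w+b(z,\bar z)+h_3,\qquad\|h_3\|_{x,tr}\le Ct^3\quad(0<t\le1).$$
Here $T$ is a holomorphic polynomial, and $b$ is a polynomial each of whose monomials contains some $\bar z_j$. Both have degree at most two, and all coefficients are bounded by $C$.

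Compare the values of $h$ at $x$ and at $e^{isr^2}x$, for $0<s\le1$. This gives $s|\sigma|\le C(\delta+s^{3/2})$. Taking $s=\delta^{2/3}$, we find $|\sigma|\le C\delta^{1/3}\le\frac12$.

Next,
$$\|b\|_{x,tr}\le C(tr)^{1-Q/p}\|\bar\partial_bb\|_{L^p(B(x,tr))}.$$
Indeed, in the coordinates of scale $tr$, both sides are seminorms on a fixed finite dimensional space of polynomials. They depend continuously on $tr$ down to $tr=0$. On the limiting quadric both are norms, because a polynomial of this form that is holomorphic in $z$ vanishes.

By (14), $\bar\partial_bb=\mu\partial_bg-\bar\partial_b(h_3+e)$. Hence $\|b\|_{x,tr}\le C(t^3+\eta)$. Finally, $T(z)=T(A_{x,r}\pi_x)+O(\eta)$ by Lemma 3.5. So (12) and (13) hold with
$$\lambda'_x=\rho^2(1+\sigma)\lambda,\qquad P'_x=P_x+\lambda\,T\circ A_{x,r}.$$

For $t=16\rho$, the right side of (13) is at most $C(\rho+\eta\rho^{-2})|\lambda'_x|$. This is at most $\delta|\lambda'_x|$, by the order in which the parameters are chosen. $\square$

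#### 3.4.2. The iteration can be continued indefinitely.

Put $r_k=\rho^kr_0$. We start with
$$v_0=0,\qquad P_{x,0}=0,\qquad\lambda_{x,0}=-r_0^2.$$
On $B(x,16r_0)$ we have
$$\log\langle f,x\rangle=\log(1-r_0^2w)+O(\varepsilon)=-r_0^2w+O(r_0^4).$$
So $(H_{r_0})$ holds.

Suppose that $v_j,\lambda_{x,j},P_{x,j}$ have been obtained for $j\le k$ by Proposition 3.7. We must check (11) at scale $r_k$. Given $x$ and $y$, let $j\le k$ be the largest index with $d(x,y)\le r_j$, and let $j=0$ if there is none. By Lemma 3.6 or the initial choice, $|\lambda_{y,j}|\le2|\lambda_{x,j}|$. By (12),
$$|\lambda_{y,k}|\le2\cdot4^{k-j}|\lambda_{x,k}|.$$
If $j<k$, then $D(x,y)\ge r_{j+1}/r_k\ge4^{k-j-1}$. Thus (11) holds in all cases, and the construction continues for every $k$.

Since $\rho^\theta\le\frac12$, we have $2^k\le r_k^{-\theta}$. So (12) gives
$$2^{-k}r_k^2\le|\lambda_{x,k}|\le2^kr_k^2,\qquad|P_{x,k+1}|\le C\sum_{j\le k}r_j^{-3\theta}\le Cr_k^{-3\theta}. \tag{15}$$

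#### 3.4.3. Convergence to a solution.

Summing the first inequality of (12) over a maximal $r_k$-separated set gives
$$\|v_{k+1}-v_k\|_{W^{1,p}}\le C\delta\,2^kr_k.$$
Hence $v_k$ converges in $W^{1,p}$ to a solution $v$, and
$$\|v\|_{W^{1,p}}\le Cr_0,\qquad|v(x)-v_k(x)|\le C\delta|\lambda_{x,k}|. \tag{16}$$
The components of $F=e^vf$ are solutions, and
$$\|F-\mathrm{id}\|_{W^{1,p}}\le Cr_0\le\gamma,\qquad\sup|F-\mathrm{id}|\le C\delta r_0^2. \tag{17}$$

### 3.5. Fifth step: injectivity and conclusion.

The upper bound in (3) follows from (1) and (17). For the lower bound, let $d=d(x,\zeta)>0$.

If $d>t_0r_0$, then (17) and the choice of $\delta$ give
$$|F(x)-F(\zeta)|\ge d^2-C\delta r_0^2\ge d^2/2.$$

Otherwise choose $k\ge0$ such that $t=d/r_k$ lies in $(\rho t_0,t_0]$. Put
$$\Psi=\log\langle F,x\rangle-P_{x,k+1}(\pi_x).$$
By (16), (12) and Lemma 3.6, the function $|v-v_{k+1}|$ is at most $C\delta\rho^2|\lambda_{x,k}|$ at both $x$ and $\zeta$. Also $|w_{x,r_{k+1}}(\zeta)|=t^2/\rho^2$. Therefore (13) yields
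$$|\Psi(\zeta)-\Psi(x)|\ge|\lambda_{x,k}|\Big(\frac{t^2}2-C(t^3+\eta+\delta\rho^2)\Big).$$
The error, divided by $t^2$, is at most $C\big(t_0+\eta(\rho t_0)^{-2}+\delta t_0^{-2}\big)\le\frac14$. By (15),
$$|\Psi(\zeta)-\Psi(x)|\ge\tfrac14\,2^{-k}d^2\ge\tfrac14\,d^{2+\theta}.$$

On the other hand, $\Psi$ is the composition of $F$ with the function
$$Y\longmapsto\log\langle Y,x\rangle-P_{x,k+1}\Big(\frac Y{\langle Y,x\rangle}-\xi_x\Big).$$
By (15), this function has Lipschitz constant at most $Cr_k^{-3\theta}\le Cd^{-3\theta}$ on the convex set $\{|Y|\le2,\ |\langle Y,x\rangle-1|\le\frac12\}$. That set contains $F(x)$ and $F(\zeta)$. Hence
$$|F(x)-F(\zeta)|\ge C^{-1}d^{2+4\theta}=C^{-1}d^{2+\gamma}.$$
This proves Theorem 1. $\square$

## 4. A result on the domain bounded by the image.

By the Jordan–Brouwer theorem, $F(\mathbb S)$ is the common boundary of a bounded domain $\Omega$ and an unbounded one. The winding number of $F$ is $\pm1$ on $\Omega$ and $0$ outside $\overline\Omega$. Part (A) below is the analogue of Stoilow factorization. Part (B) shows that embeddability in $\mathbb C^{n+1}$, known from [Ta] and [Le] for deformations that are small with their derivatives, needs only smallness in $C^0$.

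**Theorem 2.** *Let $p,\gamma,\varepsilon$ be as in Theorem 1.*

*(A) In case (a), $F$ can be chosen so that $\Omega$ is pseudoconvex and every solution $u\in W^{1,p}$ has the form $h\circ F$, with $h$ holomorphic in $\Omega$ and Hölder continuous on $\overline\Omega$.*

*(B) If $\mu$ is smooth and embeddable and $\|\mu\|_\infty<\varepsilon$, then $(\mathbb S,T_\mu)$ is CR diffeomorphic to the boundary of a smoothly bounded strictly pseudoconvex domain in $\mathbb C^{n+1}$.*

*Proof.* Suppose first that $\mu$ is smooth and embeddable. By [HL], normalization, and the extension theorems of [Oh] and [Ca], $(\mathbb S,T_\mu)$ is the smooth strictly pseudoconvex boundary of a relatively compact Stein domain $X$ in a normal Stein space $X'$ of dimension $N$. By the Lewy and Hartogs theorems, continuous solutions extend holomorphically to $X$ and continuously to $\overline X$. Let $\hat F$ be the extension of $F$.

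The fibres of $\hat F$ in $X$ are discrete. Indeed, since $F$ is injective, the closure of an irreducible component of a fibre meets $\partial X$ in at most one point. By the maximum principle, every holomorphic function on $X'$ is constant on that component, which is therefore a point. It follows that $\hat F$ is open on $X$.

By the argument principle, a point of $\Omega$ has exactly one preimage, counted with multiplicity, and a point outside $\overline\Omega$ has none. By openness, $\hat F(X)$ also avoids $\partial\Omega$. Thus $\hat F:X\to\Omega$ is biholomorphic and extends to a homeomorphism of the closures. In particular $\Omega$ is pseudoconvex, and every continuous solution factors through $F$.

*Proof of (A).* Let $\mu_j\to\mu$ as in (a), with corresponding maps $F_j$ and domains $\Omega_j$. A subsequence of $F_j$ converges uniformly and weakly in $W^{1,p}$. Its limit $F$ solves (2) and satisfies the estimates of Theorem 1.

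By the stability of winding numbers, each compact subset of $\Omega$ lies in $\Omega_j$ for large $j$. The plurisubharmonic functions $-\log\operatorname{dist}(\cdot,F_j(\mathbb S))$ converge locally uniformly on $\Omega$ to $-\log\operatorname{dist}(\cdot,\partial\Omega)$. So $\Omega$ is pseudoconvex.

Let $u\in W^{1,p}$ be a solution, and put $u_j=R_{\mu_j}\Pi u$. These functions are bounded in $W^{1,p}$. Each weak limit is a solution with projection $\Pi u$, hence equals $u$. So $u_j\to u$ uniformly.

Write $u_j=h_j\circ F_j$. By (1) and (3), the $h_j$ are uniformly bounded and uniformly Hölder on $\partial\Omega_j$, with exponent $1/(4+2\gamma)$. A function holomorphic on a bounded plane open set and continuous on its closure satisfies on the closure any Hölder condition that it satisfies on the boundary [GHH]. Applying this on complex lines gives a uniform Hölder bound on $\overline{\Omega_j}$. Extend the $h_j$ to uniformly Hölder functions on $\mathbb C^N$ and pass to a locally uniform limit $h$. Then $h$ is holomorphic in $\Omega$, and $u=h\circ F$.

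*Proof of (B).* Let $X_s\Subset X'$, for small $s>0$, be the slightly larger domains bounded by level sets of a strictly plurisubharmonic defining function of $\partial X$. By Gray's stability theorem, there are contact diffeomorphisms $\mathbb S\to\partial X_s$ converging smoothly to the inclusion as $s\to0$. They induce smooth embeddable coefficients $\mu_s\to\mu$, so $\|\mu_s\|_\infty\le\varepsilon$ for small $s$.

By the first part of the proof, $X_s$ is biholomorphic to a domain in $\mathbb C^N$. The restriction of this biholomorphism to $\overline X\subset X_s$ is the required embedding. $\square$
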